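\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\rH}{\overline{\mathcal{H}}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\KR}{\mathrm{KR}}
\newcommand{\rKR}{\overline{\mathrm{KR}}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ps}{\mathsf{p}}
\newcommand{\thk}{\mathrm{th}}
\DeclareMathOperator{\rank}{rank}

\title[Witt algebra and torsion in knot homology]{Khovanov--Rozansky homology of a nontrivial knot has torsion in all large ranks}
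\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The action of the Witt algebra on Rouquier complexes gives rise to a de Rham differential on triply graded link homology. We use it to show that the integral $\fsl(N)$ homology of a nontrivial knot has torsion for all but finitely many $N$, which is the large $N$ form of a conjecture of Shumakovitch. We also compute the symmetric $\fgl(N)$ homology of knots from triply graded homology, proving a conjecture of Marino.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Tables of integral Khovanov homology are full of torsion. Shumakovitch~\cite{Sh1} conjectured that every nontrivial knot has a homology class of order two. This is known for alternating and thin knots~\cite{Sh1,Sh2} and for large classes of adequate and semi-adequate knots~\cite{AP,PS}. Gujral and Wang~\cite{GW} proved it for knots of unknotting number one. Each of these arguments starts from a special feature of the knot.

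The same question can be asked about the $\fsl(N)$ homology of~\cite{KR1}, where the trefoil has a summand $\Z/N$. We know of no earlier result that produces torsion for an arbitrary nontrivial knot, even when $N$ may depend on the knot. In this paper we answer the question for all large $N$.

A source of torsion was found by Shumakovitch~\cite{Sh1} for $N=2$ and by Wang~\cite{Wa} for prime $N$. In characteristic $N$ the unreduced homology consists of $N$ copies of the reduced one, while over $\Q$ it can be smaller. For large $N$ we will bound the difference from below by the rank of Rasmussen's differential $d_1$ on triply graded homology~\cite{Ra}. The spectral sequence that begins with $d_1$ converges to a one-dimensional space, but this does not imply $d_1\neq0$, since all cancellation might occur on later pages. Chandler and Gorsky~\cite{CG} ruled out later differentials for the knots in the Nakagane--Sano tables by inspecting gradings. A general argument needs more structure.

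We take this structure from Khovanov and Rozansky~\cite{KR}. They showed that polynomial vector fields on the line act on Rouquier complexes, once some of the Soergel bimodules are twisted by a flat connection. Away from the diagonals these vector fields span the tangent space, so their action is itself a connection. We show that its poles are mild enough to define a de Rham differential on Hochschild cohomology. Rasmussen's $d_1$ then becomes the contraction with the Euler vector field, and Cartan's formula prevents it from vanishing. The logarithmic forms in this argument are those of Saito~\cite{Sa}. Dotsenko~\cite{Do} recently applied twisted logarithmic de Rham complexes to a different problem about the same vector fields, the rational hit conjecture.

A vector field also defines a Hochschild class, and multiplication by this class is a second differential. It was introduced by Cautis~\cite{Ca} and leads to the symmetric $\fgl(N)$ homology of Robert--Wagner~\cite{RW2} and Queffelec--Rose--Sartori~\cite{QRS}. On the basis of computer calculations, Marino~\cite{Ma} conjectured that for $N=1$ this homology of a knot has the same rank as the reduced triply graded homology. We will see that this differential behaves in the opposite way to $d_1$: on a knot it cancels nothing beyond what it cancels on the unknot.

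\subsection{Notations and definitions}
The ground field is $\Q$ unless other coefficients are shown. Let $\bx=x_1,\dots,x_n$ and $R=\Q[\bx]$. An $R$-bimodule is a module over $\Q[\bx,\by]$. For $w\in S_n$ let $R_w=\Q[\bx,\by]/(y_i-x_{w(i)})$. For a transposition $t$ let $B_t=R\otimes_{R^t}R$, and write $B_i$ when $t=(i\ i+1)$.

The Witt generators $L_m=x^{m+1}\frac{d}{dx}$, $m\ge-1$, act on polynomials in several variables by summing over the variables. Hence they act on $R$ and on $B_i$. We have
\[
L_m(x-y)=\pi_m(x,y)(x-y),\qquad \pi_m(x,y)=\frac{x^{m+1}-y^{m+1}}{x-y}.
\]
Let $B_i'$ be the bimodule $B_i$ with the twisted action $L_m-\pi_m(x_i,x_{i+1})$. To the braid generators we assign the complexes
\begin{equation}\label{eq:rq}
T_{\sigma_i}=\bigl[B_i\xrightarrow{\ 1\ }R\bigr],\qquad
T_{\sigma_i^{-1}}=\bigl[R\xrightarrow{\ y_{i+1}-x_i\ }B_i'\bigr].
\end{equation}
Both maps commute with every $L_m$. This is proved in~\cite[\S3.1]{KR} for $m\geq0$ and is clear for $m=-1$. The complex $T_\beta$ of a braid word $\beta$ is the tensor product of the complexes~\eqref{eq:rq}. Its differential $d_T$ commutes with the $L_m$, which act by the Leibniz rule. Exchanging the two complexes~\eqref{eq:rq}, as in~\cite{KR}, replaces a knot by its mirror image and affects none of our statements.

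The Hochschild cohomology $\HH(B)$ of a bimodule is the cohomology of the Koszul complex
\begin{equation}\label{eq:kos}
\Bigl(B\otimes\Lambda[\theta_1,\dots,\theta_n],\ \sum_i(x_i-y_i)\theta_i\Bigr).
\end{equation}
We write $j$ for the degree in the variables $\theta$, and all odd operators obey the Koszul sign rule. Let $E=\HH(T_\beta)$, taken termwise. Then $\cH=H(E,d_T)$ is the triply graded homology of the closure of $\beta$~\cite{Kh}.

Its $a$-degree is an affine function of $j$. Its $q$-degree is twice the polynomial degree, shifted on each term of $T_\beta$ so that $d_T$ preserves it, plus an affine function of $j$. We use the normalizations of~\cite{CG}.

From now on the closure of $\beta$ is a knot $K$, of Seifert genus $g(K)$. Its reduced triply graded homology $\rH=\rH(K)$ is finite-dimensional. The thickness $\thk(K)$ is the number of consecutive diagonals needed to support $\rH$; it is denoted $|\Delta|$ in~\cite{CG}. The unreduced and reduced $\fsl(N)$ homologies are denoted $\KR_N$ and $\rKR_N$. For a prime $p$, let $t_p(K,N)$ be the number of cyclic summands of $p$-power order in $\KR_N(K;\Z)$.

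\subsection{Results}
Let $\bar d_1$ be Rasmussen's differential on $\rH$, recalled in subsection~\ref{ss:red}.

\begin{theorem}\label{th:main}
Let $K$ be a knot, $N\ge2$, and let $\mu$ be the largest power of a prime $p$ that divides $N$. Then $\rank\bar d_1\ge g(K)$ and
\begin{equation}\label{eq:main}
t_p(K,N)\ \ge\ \rank\bar d_1-\tfrac N2\bigl(\dim\rH(K)-\dim\rKR_\mu(K)\bigr).
\end{equation}
In particular, $t_p(K,N)\ge g(K)$ whenever $\mu>\thk(K)$.
\end{theorem}

The last bound is attained by the torus knots $T(2,2g+1)$ at $N=2$.

\begin{corollary}\label{cor:main}
If $K$ is nontrivial, then $\KR_N(K;\Z)$ has torsion for every $N$ that does not divide $\mathrm{lcm}\bigl(1,2,\dots,\thk(K)\bigr)$.
\end{corollary}

Indeed, such an $N$ is divisible by a prime power greater than $\thk(K)$.

We do not prove Shumakovitch's original conjecture. At $N=2$ the inequality~\eqref{eq:main} gives $2$-torsion only for knots with $\dim\rH-\dim\rKR_2<\rank\bar d_1$.

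Our second result contains Marino's conjecture as the case $N=1$. Its extension to all colors is Theorem~\ref{th:col}.

\begin{theorem}\label{th:sym}
For every knot $K$ and every $N\ge1$, the symmetric $\fgl(N)$ homology of $K$ is isomorphic to $\rH(K)\otimes\Q[x]/(x^N)$.
\end{theorem}

\section{Preliminaries}

\subsection{Rasmussen's differentials}\label{ss:red}
For $m\ge0$ the operator
\begin{equation}\label{eq:dm}
d_m=\frac1{m+1}\sum_i\pi_m(x_i,y_i)\frac{\partial}{\partial\theta_i}
\end{equation}
anticommutes with the Koszul differential~\eqref{eq:kos}, because $\sum_i x_i^{m+1}=\sum_i y_i^{m+1}$ on every term of $T_\beta$. Thus $d_m$ acts on $E$ and on $\cH$.

Let $\bar x=\frac1n\sum_ix_i$ and $\Theta=\sum_i\theta_i$. The complex $T_\beta$ is obtained by adjoining $\bar x$ to a complex written in the variables $x_i-\bar x$ and $y_i-\bar x$. The Koszul differential involves only the differences $\theta_i-\theta_{i'}$. Therefore
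\begin{equation}\label{eq:split}
E=\overline E[\bar x]\otimes\Lambda[\Theta],\qquad \cH=\rH[\bar x]\otimes\Lambda[\Theta],\qquad \rH=H(\overline E,d_T).
\end{equation}
Formula~\eqref{eq:dm} in the variables $x_i-\bar x$, $y_i-\bar x$ defines operators $\bar d_m$ on $\overline E$ and $\rH$, with $\bar d_0=0$.

\begin{lemma}\label{lm:dN}
For $N\ge1$, the homology of $(\cH,d_N)$ is that of the complex
\[
\bigl(\rH[\bar x]/(\bar x^N),\,D_N\bigr),\qquad D_N=\sum_{m=1}^N\binom Nm\bar x^{N-m}\bar d_m.
\]
\end{lemma}

\begin{proof}
The binomial formula shows that $d_N$ restricts to $D_N$ on $\rH[\bar x]$. The left and right actions of $R$ agree on $E$, so
\[
d_N(\Theta e)=\Bigl(\sum_ix_i^N\Bigr)e-\Theta\,d_Ne .
\]
The variables at the two ends of a braid strand are homotopic on $T_\beta$, see~\cite{Ra,KR}. Since $K$ is a knot, every $x_i$ acts on $\cH$ as $\bar x$. Hence $(\cH,d_N)$ is the cone of the injective endomorphism $n\bar x^N$ of $(\rH[\bar x],D_N)$.
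\end{proof}

\subsection{Results that we use}\label{ss:facts}

\begin{itemize}
\item[(A)] The Hochschild cohomology of a tensor product of bimodules $B_i$ is a free $R$-module of finite rank~\cite[\S4]{Ra}.

\item[(B)] The total homology of the double complex $(E,d_T,d_N)$ is $\KR_N(K;\Q)$. Thus there is a spectral sequence from $(\cH,d_N)$ to $\KR_N(K;\Q)$, see~\cite[\S5]{Ra} and~\cite{We}.

\item[(C)] If $N>\thk(K)$, then $\dim\rKR_N(K)=\dim\rH(K)$, see~\cite[\S2]{CG}.

\item[(D)] Let $P(t)=t^N+a_1t^{N-1}+\dots+a_N$, with formal coefficients. A diagram of $K$ with a base point defines a bounded complex $C$ of finitely generated graded free modules over $\Z[a_1,\dots,a_N,x]/(P(x))$. Setting all $a_i$ to zero gives a complex with homology $\KR_N(K;\Z)$. Its rationalization is the homology of~\cite{KR1}. See~\cite{RW1,ETW,Wa}.

\item[(E)] Specialize $P$ to a rational polynomial and $x$ to a rational root of multiplicity $\mu$. Then the homology of the specialized complex $C$ has dimension $\dim\rKR_\mu(K)$. This is the reduced form~\cite{We} of the theorem of Rose and Wedrich~\cite{RoW}.

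\item[(F)] The Lie algebra $\fsl(2)$ acts on $\rH(K)$, preserving the $a$-degree. Its Cartan generator acts as $q/2$, see~\cite{GHM}.

\item[(G)] The space $\rH(K)$ is nonzero in $q$-degree $2g(K)$. Indeed, by~\cite{BPRW} its dimension in $q$-degree $2i$ is at least that of rational knot Floer homology in Alexander degree $i$. The latter is nonzero for $i=g(K)$ by~\cite{OS}.
\end{itemize}

\section{A de Rham differential on Hochschild cohomology}

\subsection{Main theorem}
Each term of $T_\beta$ is a direct sum of bimodules
\[
B=B_{i_1}\otimes_R\dots\otimes_RB_{i_\ell},
\]
in which some of the factors are primed. We regard $B$ as a commutative algebra, generated by $\ell+1$ sets of variables $\mathbf z^0=\bx,\mathbf z^1,\dots,\mathbf z^\ell=\by$. Let $\alpha_c=z^{c-1}_{i_c}-z^{c-1}_{i_c+1}$, and let $f$ be the product of the $\alpha_c$ over the primed factors. If $L_m^\circ$ denotes the untwisted derivation of $B$, then
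\begin{equation}\label{eq:tw}
L_m=L_m^\circ-\frac{L_m^\circ(f)}{f}.
\end{equation}

Define a grading $h$ on $\HH(B)$ by
\[
h=(\text{polynomial degree})-\deg f+j .
\]
Both $d_T$ and $d_1$ preserve $h$. Moreover, $h-q/2$ is a function of the $a$-degree.

\begin{theorem}\label{th:cartan}
There is an odd operator $\kappa$ on $E$ which anticommutes with $d_T$ and satisfies
\[
\kappa\,d_1+d_1\kappa=h .
\]
\end{theorem}

We construct $\kappa$ away from the diagonals, and then show that it has no poles.

\subsection{The connection defined by the Witt algebra}
Let $\delta=\prod_{i<i'}(x_i-x_{i'})$. The subscript $\delta$ means that $\delta$ is inverted. The algebra $B$ is obtained from $R$ by a chain of quadratic extensions. At step $c$ we adjoin a root of a polynomial whose two roots differ by $\alpha_c$. Hence $B_\delta$ is a product of algebras $(R_w)_\delta$.

A factor with $w\ne1$ has zero Hochschild cohomology, because some $x_i-y_i$ is invertible on it. Put
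\[
M=\HH^0(B)=\{b\in B\mid (x_i-y_i)b=0\text{ for all }i\}.
\]
Then $M_\delta$ is the product of the factors with $w=1$. We identify $\theta_i$ with $dx_i$, so that $R\otimes\Lambda[\theta_1,\dots,\theta_n]$ becomes the algebra $\Omega$ of differential forms. This gives
\begin{equation}\label{eq:gen}
\HH(B)_\delta=M_\delta\otimes_R\Omega,\qquad d_1=\sum_ix_i\frac{\partial}{\partial\theta_i}.
\end{equation}
So $d_1$ is the contraction with the Euler vector field $L_0$.

On each factor $R_\delta$ of $M_\delta$ the element $f$ is invertible. Define a connection on this factor by
\[
\nabla=d-\frac{df}{f}.
\]
A derivation kills idempotents, so $L_m^\circ$ preserves each factor and acts on it in the standard way. By~\eqref{eq:tw}, the covariant derivative along the vector field $L_m$ is therefore the operator $L_m$:
\begin{equation}\label{eq:nabla}
\nabla_{L_m}=L_m .
\end{equation}

The coefficients of the vector fields $L_{-1},\dots,L_{n-2}$ form a Vandermonde matrix with determinant $\pm\delta$. Thus these fields are a basis of derivations of $R_\delta$. It follows from~\eqref{eq:nabla} that an $R$-linear map commuting with the Witt action commutes with $\nabla$. This applies to all components of $d_T$.

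Let
\[
\kappa=\sum_i\theta_i\nabla_{\partial/\partial x_i}
\]
be the de Rham differential of $\nabla$ on~\eqref{eq:gen}. We have just seen that it anticommutes with $d_T$ on $E_\delta$. A direct calculation gives Cartan's formula
\begin{equation}\label{eq:cartan}
\kappa\,d_1+d_1\kappa=\nabla_{L_0}+\sum_i\theta_i\frac{\partial}{\partial\theta_i}=h .
\end{equation}

\subsection{Behavior along a diagonal}
Fix $\alpha=x_i-x_{i'}$, the transposition $t=(i\ i')$, and the prime ideal $\fp=(\alpha)$ of $R$. The next lemma is Soergel's localization in codimension one~\cite{So}, in a form which keeps track of the twisting.

\begin{lemma}\label{lm:loc}
The algebra $B_\fp$ is a product of algebras, each of which is isomorphic as a bimodule to $(B_t^{\otimes r}\otimes_RR_w)_\fp$ for some $r\ge0$ and $w\in S_n$. In a factor with $r=0$, all the elements $\alpha_c$ are invertible.
\end{lemma}

\begin{proof}
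We add the tensor factors of $B$ one at a time. The algebra $(B_t^{\otimes r})_\fp$ is local, and each of its right variables is congruent to the corresponding left variable modulo the maximal ideal. At step $c$ the element $\alpha_c$ is a difference of two of these right variables.

If they are the two variables exchanged by $t$, then the quadratic extension replaces $r$ by $r+1$. Otherwise $\alpha_c$ is invertible, and the extension splits into two factors with the same $r$, differing only in $w$. A factor with $r=0$ is produced by steps of the second kind only.
\end{proof}

\begin{lemma}\label{lm:reg}
The operator $\kappa$ preserves $\HH(B)\subset\HH(B)_\delta$.
\end{lemma}

\begin{proof}
By (A), the module $\HH(B)$ is free. Hence it embeds in $\HH(B)_\delta$, and it is the intersection of $\HH(B)_\delta$ with the modules $\HH(B)_\fp$, taken over the primes $\fp=(x_i-x_{i'})$. So it suffices to show that $\kappa$ preserves each $\HH(B)_\fp$. The Witt action, the connection and Hochschild cohomology all respect the decomposition of Lemma~\ref{lm:loc}, so we treat one factor at a time.

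Suppose $w\notin\{1,t\}$. Then one of the coefficients of the Koszul differential is invertible on the factor, and its Hochschild cohomology is zero.

Suppose $r=0$ and $w=t$. Then the Hochschild cohomology of the factor is a nonzero torsion module. By (A), such a factor does not occur.

Suppose $r=0$ and $w=1$. Then the Hochschild cohomology is $\Omega_\fp$. By Lemma~\ref{lm:loc} the element $f$ is a unit of $R_\fp$, so $\kappa=d-\frac{df}{f}\wedge$ preserves $\Omega_\fp$.

It remains to consider $r\ge1$ and $w\in\{1,t\}$. Forgetting the grading, we have $B_t\otimes_RR_t\cong B_t$ and $B_t\otimes_RB_t\cong B_t\oplus B_t$. So the factor is, as a bimodule, a direct sum of copies of $(B_t)_\fp$. On
\[
B_t=R[y_i]/\bigl((y_i-x_i)(y_i-x_{i'})\bigr)
\]
the Koszul differential is $(x_i-y_i)\,d\alpha$. The kernel of $x_i-y_i$ is generated by $y_i-x_{i'}$, and its cokernel is generated by $1$. Restricted to $\by=\bx$, these generators become $\alpha$ and $1$. Hence, under~\eqref{eq:gen},
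\[
\HH^0(B_t)=\alpha R,\qquad \HH(B_t)=\alpha\,\Omega+d\alpha\wedge\Omega=\alpha\,\Omega(\log\alpha).
\]
Here $\Omega(\log\alpha)$ is the algebra generated by $\Omega$ and $d\alpha/\alpha$. Therefore the Hochschild cohomology of our factor is
\begin{equation}\label{eq:log}
M'\otimes_R\Omega(\log\alpha),
\end{equation}
where $M'$ is the corresponding summand of $M_\fp$.

The Witt algebra preserves the ideal generated by the differences $x_1-y_1,\dots,x_n-y_n$, so it preserves $M$ and $M'$. The fields $L_{-1},\dots,L_{n-2}$ are tangent to the hyperplane $\alpha=0$, and their determinant is $\alpha$ times a unit of $R_\fp$. The tangent fields have colength one among all derivations of $R_\fp$, so $L_{-1},\dots,L_{n-2}$ form a basis of them. This module of tangent fields is dual to $\Omega^1(\log\alpha)_\fp$. By~\eqref{eq:nabla},
\[
\nabla M'\subset M'\otimes_R\Omega^1(\log\alpha).
\]
Since $\Omega(\log\alpha)$ is closed under products and under $d$, the operator $\kappa$ preserves~\eqref{eq:log}.
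\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cartan}]
By Lemma~\ref{lm:reg}, $\kappa$ restricts from $E_\delta$ to $E$. The relation~\eqref{eq:cartan} and the anticommutation with $d_T$ hold on $E_\delta$, hence on $E$.
\end{proof}

\subsection{The rank of the first differential}

\begin{proposition}\label{pr:rank}
The complex $(\rH,\bar d_1)$ is exact in every degree $h\ne0$, and $\rank\bar d_1\ge g(K)$.
\end{proposition}

\begin{proof}
By Theorem~\ref{th:cartan}, $\kappa$ acts on $\cH$, and $\kappa/h$ is a contracting homotopy for $d_1$ in each degree $h\neq0$. Lemma~\ref{lm:dN} with $N=1$ identifies the homology of $(\cH,d_1)$ with that of $(\rH,\bar d_1)$, preserving $h$. This proves the first claim.

Write $g=g(K)$. By (G), $\rH$ is nonzero in some bidegree $(q,a)=(2g,a_0)$. By (F), it is then nonzero in the $g+1$ bidegrees
\[
(2g,a_0),\ (2g-4,a_0),\ \dots,\ (-2g,a_0).
\]
These have distinct values of $h$, so at least $g$ of them have $h\ne0$. For each such value the corresponding summand of $(\rH,\bar d_1)$ is a nonzero exact complex. It contributes at least one to the rank of $\bar d_1$.
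\end{proof}

\section{Torsion in $\fsl(N)$ homology}

By the universal coefficient theorem,
\begin{equation}\label{eq:uct}
2\,t_p(K,N)=\dim\KR_N(K;\F_p)-\dim\KR_N(K;\Q).
\end{equation}
We estimate the two terms separately.

\subsection{An upper bound in characteristic zero}

\begin{lemma}\label{lm:up}
$\dim\KR_N(K;\Q)\le N\dim\rH-2\rank\bar d_1$.
\end{lemma}

\begin{proof}
By (B) and Lemma~\ref{lm:dN},
\[
\dim\KR_N(K;\Q)\le\dim H(\cH,d_N)=N\dim\rH-2\rank D_N,
\]
where $D_N$ acts on $\rH[\bar x]/(\bar x^N)$. For $e\in\rH$, the coefficient of $\bar x^{N-1}$ in $D_Ne$ is $N\bar d_1e$. Hence $\rank D_N\ge\rank\bar d_1$.
\end{proof}

\subsection{A lower bound in characteristic $p$}
For $N=p$ the next lemma follows from Wang's theorem~\cite{Wa}. We give an argument by semicontinuity, which works for all $N$.

\begin{lemma}\label{lm:low}
If $\mu$ is the largest power of $p$ dividing $N$, then
\[
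\dim\KR_N(K;\F_p)\ge N\dim\rKR_\mu(K).
\]
\end{lemma}

\begin{proof}
Let $C'$ be the base change of the complex $C$ of (D) to $\F_p[\tau]$ along
\[
P(t)\mapsto t^N-\tau^N,\qquad x\mapsto\tau .
\]
Modulo $\tau^N$ the polynomial $P$ becomes $t^N$, so the homology of $C'/\tau^NC'$ is $\KR_N(K;\F_p)$.

As a complex of graded free $\F_p[\tau]$-modules, $C'$ is a direct sum of copies of $\F_p[\tau]$ and of two-term complexes $\F_p[\tau]\xrightarrow{\tau^e}\F_p[\tau]$. Let $\rho$ be the number of summands of the first kind. Then
\[
\dim\KR_N(K;\F_p)\ge N\rho,\qquad \rho=\dim H\bigl(C'/(\tau-1)C'\bigr).
\]

Write $N=\mu\nu$. Let $C''$ be the base change of $C$ to $\Z$ along
\[
P(t)\mapsto(t^\nu-1)^\mu,\qquad x\mapsto1 .
\]
Since $(t^\nu-1)^\mu\equiv t^N-1\pmod p$, we have $C''\otimes\F_p=C'/(\tau-1)C'$. The complex $C''$ consists of free abelian groups, so $\rho\ge\dim H(C''\otimes\Q)$. Over $\Q$, the number $1$ is a root of $(t^\nu-1)^\mu$ of multiplicity $\mu$. By (E), the last dimension equals $\dim\rKR_\mu(K)$.
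\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Substituting Lemmas~\ref{lm:up} and~\ref{lm:low} into~\eqref{eq:uct} gives~\eqref{eq:main}. The bound $\rank\bar d_1\ge g(K)$ is Proposition~\ref{pr:rank}. If $\mu>\thk(K)$, then the last term of~\eqref{eq:main} vanishes by (C).
\end{proof}

\section{Witt generators as Hochschild classes}

\subsection{Symmetric homology}
We now color $K$ by an integer $k\ge1$. Let $\Sym=\Q[\ps_1,\dots,\ps_k]$ be the ring of symmetric polynomials in $k$ variables, the $\ps_r$ being power sums. Each variable $x_i$ or $y_i$ is replaced by an alphabet $X_i$ or $Y_i$ of size $k$. Now $R=\Sym^{\otimes n}$, and $T_\beta$ is the Rickard complex of singular Soergel bimodules~\cite{WW}. For $k=1$ it is the previous complex. We need two of its properties, for which see~\cite{RoW,HRW}:
\begin{itemize}
\item[(i)] on every term of $T_\beta$ we have $\sum_i\ps_r(X_i)=\sum_i\ps_r(Y_i)$;
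\item[(ii)] if a strand of $\beta$ joins the positions $i$ and $i'$, then $\ps_r(X_i)$ and $\ps_r(Y_{i'})$ are homotopic as endomorphisms of the complex of bimodules $T_\beta$.
\end{itemize}

The complex $E=\HH(T_\beta)$ is computed with odd variables $\theta_{i,r}$, $1\le r\le k$, and the Koszul differential $\sum_{i,r}\bigl(\ps_r(X_i)-\ps_r(Y_i)\bigr)\theta_{i,r}$. The vector field $L_{N-1}$ is a derivation of $R$, with $L_{N-1}\ps_r=r\,\ps_{N+r-1}$. Its Hochschild class acts on $E$ as multiplication by
\[
\omega_N=\sum_{i,r}r\,\ps_{N+r-1}(X_i)\,\theta_{i,r}.
\]
This is Cautis's differential~\cite{Ca}, transported from Hochschild homology by Poincar\'e duality.

Robert and Wagner~\cite{RW2} showed that on each term of $T_\beta$ the homology of $\omega_N$ lies in a single Hochschild degree, where it is their state space. Hence the $k$-colored symmetric $\fgl(N)$ homology is
\[
S^k_N(K)=H(E,d_T+\omega_N).
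\]
It carries the two combinations of the three gradings for which $d_T+\omega_N$ is homogeneous.

\begin{theorem}\label{th:col}
Let $\Theta_r=\sum_i\theta_{i,r}$. There is a complex $\mathcal E$ of graded $\Sym$-modules, independent of $N$, such that $E\cong\mathcal E\otimes\Lambda[\Theta_1,\dots,\Theta_k]$ and, for every $N\geq1$,
\[
S^k_N(K)\cong H\Bigl(\mathcal E\overset{\mathrm L}{\otimes}_{\Sym}\Sym/(\ps_N,\dots,\ps_{N+k-1})\Bigr).
\]
The isomorphism preserves both gradings up to an overall shift.
\end{theorem}

\subsection{Sliding the coefficients of a vector field}
Let $I\subset R$ be the ideal generated by all differences $\ps_r(X_i)-\ps_r(X_{i'})$. Strand variables are slid along braids in~\cite{KR}, and conjugation by the sliding homotopies is a basic tool of~\cite{GH}. We apply the same device to the coefficients of $\omega_N$.

\begin{lemma}\label{lm:slide}
Let $\omega=\sum f_{i,r}\theta_{i,r}$ and $\omega'=\sum f'_{i,r}\theta_{i,r}$, with coefficients in $R$. If $f_{i,r}-f'_{i,r}\in I$ for all $i$ and $r$, then the complexes $(E,d_T+\omega)$ and $(E,d_T+\omega')$ are isomorphic.
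\end{lemma}

\begin{proof}
We may change the coefficients one at a time. So assume that $\omega-\omega'=\varphi\,\theta$, where $\theta$ is one of the $\theta_{i,r}$ and $\varphi\in I$.

The left and right actions of $R$ agree on $E$, and the permutation of $\beta$ is an $n$-cycle. Therefore (ii) gives an odd operator $\xi$ on $E$, induced by bimodule maps, with $d_T\xi+\xi d_T=\varphi$. It commutes with $R$ and anticommutes with all $\theta_{i,r}$.

The operator $U=1+\xi\theta$ is invertible, since $(\xi\theta)^2=0$. It commutes with $\omega'$, and
\[
d_TU-Ud_T=\varphi\,\theta=U(\omega-\omega').
\]
Hence $(d_T+\omega')U=U(d_T+\omega)$.
\end{proof}

If $\omega$ and $\omega'$ are homogeneous of the same degree, then $\xi$ can be chosen homogeneous. In that case $U$ preserves the two gradings of the total complex.

\begin{proof}[Proof of Theorem~\ref{th:col}]
By (i), the operators
\[
\partial_r=\frac1n\sum_i\frac{\partial}{\partial\theta_{i,r}},\qquad 1\le r\le k,
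\]
anticommute with the Koszul differential, so they act on $E$. They are $R$-linear and anticommute with $d_T$. Together with the $\Theta_r$ they generate a Clifford algebra:
\[
\partial_r\Theta_{r'}+\Theta_{r'}\partial_r=\delta_{rr'}.
\]
Therefore $E=\mathcal E\otimes\Lambda[\Theta_1,\dots,\Theta_k]$, where $\mathcal E=\bigcap_r\ker\partial_r$.

Let $\Sym$ act on $\mathcal E$ through the homomorphism $\iota\colon\Sym\to R$ given by $\iota(\ps_r)=\frac1n\sum_i\ps_r(X_i)$ for $1\le r\le k$. For every $\varphi\in\Sym$ and every $i$ we have $\varphi(X_i)\equiv\iota(\varphi)$ modulo $I$. By Lemma~\ref{lm:slide} we may thus replace $\omega_N$ with
\[
\sum_{r=1}^k r\,\iota(\ps_{N+r-1})\,\Theta_r .
\]
The resulting complex is the Koszul complex of $\ps_N,\dots,\ps_{N+k-1}$ with coefficients in $\mathcal E$.

These $k$ power sums in $k$ variables have no common zero other than the origin. Indeed, their vanishing is a Vandermonde system for the multiplicities of the distinct nonzero coordinates. So they form a regular sequence in $\Sym$, and the Koszul complex computes the derived tensor product.
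\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sym}]
For $k=1$ we have $\mathcal E=\overline E[\bar x]$ and $\iota(\ps_1)=\bar x$, in the notations of~\eqref{eq:split}. Theorem~\ref{th:col} gives
\[
S^1_N(K)\cong H\bigl(\overline E\otimes\Q[\bar x]/(\bar x^N),\,d_T\bigr)=\rH(K)\otimes\Q[\bar x]/(\bar x^N).\qedhere
\]
\end{proof}

\begin{thebibliography}{BPRW}
\bibitem[AP]{AP} M.~Asaeda and J.~Przytycki, \emph{Khovanov homology: torsion and thickness}, Advances in topological quantum field theory, Kluwer, 2004.
\bibitem[BPRW]{BPRW} A.~Beliakova, K.~Putyra, L.-H.~Robert and E.~Wagner, \emph{A proof of Dunfield--Gukov--Rasmussen conjecture}, arXiv:2210.00878.
\bibitem[Ca]{Ca} S.~Cautis, \emph{Remarks on coloured triply graded link invariants}, Algebr. Geom. Topol. 17 (2017).
\bibitem[CG]{CG} A.~Chandler and E.~Gorsky, \emph{Structures in HOMFLY-PT homology}, arXiv:2209.13058.
\bibitem[Do]{Do} V.~Dotsenko, \emph{Twisted logarithmic de Rham complexes and the rational hit conjecture}, arXiv:2610.26028.
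\bibitem[ETW]{ETW} M.~Ehrig, D.~Tubbenhauer and P.~Wedrich, \emph{Functoriality of colored link homologies}, Proc. Lond. Math. Soc. 117 (2018).
\bibitem[GH]{GH} E.~Gorsky and M.~Hogancamp, \emph{Hilbert schemes and $y$-ification of Khovanov--Rozansky homology}, Geom. Topol. 26 (2022).
\bibitem[GHM]{GHM} E.~Gorsky, M.~Hogancamp and A.~Mellit, \emph{Tautological classes and symmetry in Khovanov--Rozansky homology}, Duke Math. J. 173 (2024).
\bibitem[GW]{GW} O.~S.~Gujral and J.~Wang, \emph{A minimality property for knots without Khovanov 2-torsion}, Algebr. Geom. Topol. 25 (2025).
\bibitem[HRW]{HRW} M.~Hogancamp, D.~Rose and P.~Wedrich, \emph{Link splitting deformation of colored Khovanov--Rozansky homology}, arXiv:2107.09590.
\bibitem[Kh]{Kh} M.~Khovanov, \emph{Triply-graded link homology and Hochschild homology of Soergel bimodules}, Internat. J. Math. 18 (2007).
\bibitem[KR1]{KR1} M.~Khovanov and L.~Rozansky, \emph{Matrix factorizations and link homology}, Fund. Math. 199 (2008).
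\bibitem[KR]{KR} M.~Khovanov and L.~Rozansky, \emph{Positive half of the Witt algebra acts on triply graded link homology}, Quantum Topol. 7 (2016).
\bibitem[Ma]{Ma} L.~Marino, \emph{Computing the symmetric $\fgl_1$-homology}, arXiv preprint, 2023.
\bibitem[OS]{OS} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and genus bounds}, Geom. Topol. 8 (2004).
\bibitem[PS]{PS} J.~Przytycki and R.~Sazdanovi\'c, \emph{Torsion in Khovanov homology of semi-adequate links}, Fund. Math. 225 (2014).
\bibitem[QRS]{QRS} H.~Queffelec, D.~Rose and A.~Sartori, \emph{Annular evaluation and link homology}, arXiv:1802.04131.
\bibitem[Ra]{Ra} J.~Rasmussen, \emph{Some differentials on Khovanov--Rozansky homology}, Geom. Topol. 19 (2015).
\bibitem[RW1]{RW1} L.-H.~Robert and E.~Wagner, \emph{A closed formula for the evaluation of foams}, Quantum Topol. 11 (2020).
\bibitem[RW2]{RW2} L.-H.~Robert and E.~Wagner, \emph{Symmetric Khovanov--Rozansky link homologies}, J. \'Ec. polytech. Math. 7 (2020).
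\bibitem[RoW]{RoW} D.~Rose and P.~Wedrich, \emph{Deformations of colored $\fsl_N$ link homologies via foams}, Geom. Topol. 20 (2016).
\bibitem[Sa]{Sa} K.~Saito, \emph{Theory of logarithmic differential forms and logarithmic vector fields}, J. Fac. Sci. Univ. Tokyo 27 (1980).
\bibitem[Sh1]{Sh1} A.~Shumakovitch, \emph{Torsion of Khovanov homology}, Fund. Math. 225 (2014).
\bibitem[Sh2]{Sh2} A.~Shumakovitch, \emph{Torsion in the Khovanov homology of homologically thin knots}, J. Knot Theory Ramifications 30 (2021).
\bibitem[So]{So} W.~Soergel, \emph{Kazhdan--Lusztig-Polynome und unzerlegbare Bimoduln \"uber Polynomringen}, J. Inst. Math. Jussieu 6 (2007).
\bibitem[Wa]{Wa} J.~Wang, \emph{On $\fsl(N)$ link homology with mod $N$ coefficients}, arXiv:2111.02287.
\bibitem[WW]{WW} B.~Webster and G.~Williamson, \emph{A geometric construction of colored HOMFLYPT homology}, Geom. Topol. 21 (2017).
\bibitem[We]{We} P.~Wedrich, \emph{Exponential growth of colored HOMFLY-PT homology}, Adv. Math. 353 (2019).
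\end{thebibliography}

\end{document}
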